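\documentclass[reqno,10pt]{article}
\usepackage{a4wide,mathrsfs,mathtools,amsmath,amsthm,amssymb,longtable}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{{\rm D}}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\div}{{\rm div}}
\newcommand{\LIP}{{\rm LIP}}
\newcommand{\Cyl}{{\rm Cyl}}
\newcommand{\WD}{{\rm WD}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\conv}{{\rm conv}}
\newcommand{\ppi}{\boldsymbol\pi}
\newcommand{\fr}{\penalty-20\null\hfill\(\blacksquare\)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Strong density of Lipschitz functions on weighted Banach spaces}
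\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Lipschitz functions are strongly dense in the Sobolev space of every finite measure on a separable Banach space if and only if both the space and its dual have the Radon--Nikod\'ym property. We find the optimal hypotheses for describing the Sobolev space via divergence and via weak differentials, and we construct a reflexive Sobolev space whose cotangent module is not reflexive.
\end{abstract}

\section{Introduction}
On a complete and separable metric measure space, Lipschitz functions are dense in energy in the Sobolev space \(W^{1,p}\) \cite{AGS,EB}, and continuous functions are dense in norm \cite{EBPC}. Strong (that is, norm) density of Lipschitz functions is known under extra assumptions: doubling and a Poincar\'e inequality \cite{Ch}, finite Hausdorff dimension \cite{EBS}, or reflexivity of \(W^{1,p}\) \cite{ACM}. The last condition holds for \(p\in(1,\infty)\) and every finite measure on a separable reflexive Banach space \cite{Sav}.

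For a finite measure \(\mu\) on a separable Banach space \(\B\) and \(p\in(1,\infty)\), Pasqualetto and Rajala \cite{PR} compared \(W^{1,p}(\B,\mu)\) with two linear constructions. The first uses integration by parts against vector fields with divergence, as in \cite{BBS}. They proved that it gives \(W^{1,p}(\B,\mu)\) when \(\B\) has the Radon--Nikod\'ym property. The second closes the Fr\'echet differential on an algebra of smooth functions, and gives \(W^{1,p}(\B,\mu)\) when \(\B\) is reflexive. They recorded two open problems: whether Lipschitz functions are always strongly dense, and whether reflexivity of the Sobolev space implies reflexivity of the cotangent module, a question of Gigli \cite[Remark 2.2.11]{Gi}. Later work includes density in energy of cylindrical functions for all \(p\in[1,\infty)\) \cite{LP,Pa}, a characterisation of reflexivity via derivations \cite{AILP2}, and closability of the differential for log-concave measures \cite{AGSS}.

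Here we determine the Banach spaces on which each of these constructions works, and we answer both questions in the negative. The main results are the following:
\begin{itemize}
\item Theorem \ref{thm:main} shows, for every \(p\in[1,\infty)\), that weak differentials describe \(W^{1,p}(\B,\mu)\) for all \(\mu\) if and only if \(\B\) is an Asplund space with the Radon--Nikod\'ym property. The same condition is equivalent to the strong density of cylindrical functions, and to that of Lipschitz functions. On every other separable Banach space, Theorem \ref{thm:fail} shows that no prescribed modulus of continuity gives a class that is dense for all \(\mu\).
\item Theorem \ref{thm:div} shows that the description via divergence characterises the Radon--Nikod\'ym property. Theorem \ref{thm:alg} shows that reflexivity is necessary if all compatible algebras and all equivalent norms are allowed.
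\item Theorem \ref{thm:torus} gives a compact geodesic space with reflexive Sobolev space and non-reflexive cotangent module. By Proposition \ref{prop:refl}, there is no such example inside the spaces of Theorem \ref{thm:main}.
\end{itemize}

The obstruction to density is already visible in a simple example, a variation on the Hilbert cubes used for non-reflexivity in \cite[Proposition 44]{ACM} and \cite[Section 12.5]{He}. Give \(\prod_{n\geq1}[0,2^{-n}]\) the product probability measure and the distance \(\sum_n\min\{|x_n-y_n|,4^{-n}\}\). Curves have the same length as for the \(\ell^1\) distance, so \(f(x)=\sum_nx_n\) has upper gradient \(1\). The mean of \(\partial_nf\) is \(1\), whereas for a Lipschitz function \(g\) the mean of \(\partial_ng\) is at most \(2^{-n}{\rm Lip}(g)\). Hence the minimal weak upper gradient of \(f-g\) has mean at least \(1\). Our task is to reproduce this behaviour inside every Banach space that fails one of the two Radon--Nikod\'ym conditions, and to exclude it in all the others.

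\subsection*{List of symbols}
\begin{longtable}{p{2.4cm}p{11.4cm}}
\(\LIP^1_b(\B)\) & bounded Lipschitz functions of class \(C^1\).\\
\(\Cyl(\B)\) & smooth cylindrical functions; see \eqref{eq:cyl}.\\
\(C^\vartheta(\X)\) & functions having a multiple of \(\vartheta\) as a modulus of continuity.\\
\(|\D_\mu f|\) & minimal \(p\)-weak upper gradient of \(f\).\\
\(D_q(\div_\mu)\) & vector fields with divergence; see \eqref{eq:div}.\\
\(\WD^p_\mu(f;\mathscr A)\) & weak differentials of \(f\); see \eqref{eq:WD}.\\
\(J\) & the James space; see \eqref{eq:J}.
\end{longtable}

\section{Preliminaries}
Banach spaces are real, \(p\in[1,\infty)\), and \(q\in(1,\infty]\) is the conjugate exponent. As in \cite{PR}, a \textbf{weighted Banach space} \((\B,\mu)\) consists of a separable Banach space and a finite Borel measure on it. We write \(L^p(\mu;\B)\) for the Lebesgue--Bochner space and \(|\cdot|\) for pointwise norms.

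\subsection{Classical notions on Banach spaces}
\subsubsection*{Radon--Nikod\'ym property and Asplund spaces}
A Banach space \(\B\) has the \textbf{Radon--Nikod\'ym property} (RNP) if every \(\B\)-valued measure of bounded variation that is absolutely continuous with respect to a finite measure has a Bochner integrable density. It is \textbf{Asplund} if \(\B^*\) has the RNP. We use the following facts for separable \(\B\); see \cite{DU} and \cite[Chapter 5]{BL}.
\begin{itemize}
\item[(B1)] \(\B\) is Asplund if and only if \(\B^*\) is separable. In this case \(L^r(\mu;\B)^*=L^{r'}(\mu;\B^*)\) for all \(r\in[1,\infty)\), where \(r'\) is conjugate to \(r\).
\item[(B2)] If \(\B\) fails the RNP, it contains a non-empty bounded closed convex set \(C\) whose slices \(\{x\in C:\xi(x)>\sup_C\xi-\eta\}\), with \(\xi\in\B^*\) and \(\eta>0\), have diameters bounded away from zero. There is also a nowhere differentiable Lipschitz curve \([0,1]\to\B\).
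\item[(B3)] A weakly\(^*\) sequentially continuous element of \(\B^{**}\) belongs to \(\B\). This follows from the Krein--\v Smulian theorem.
\end{itemize}

\subsubsection*{The James space}
The \textbf{James space} \(J\) \cite{Ja} consists of the sequences \(a\in c_0\) for which
\begin{equation}\label{eq:J}
\|a\|_J\coloneqq\sup_{n_0<\dots<n_k}\Big(\sum_{i=1}^k|a_{n_i}-a_{n_{i-1}}|^2\Big)^{1/2}<\infty.
\end{equation}
It is Asplund, has the RNP, and is not reflexive. The unit vectors \(e_n\) form a monotone basis of \(J\), and the coordinate functionals \(e_n^*\), which have norm at most \(1\), form a basis of \(J^*\). See \cite[Section 3.4]{AK}.

\subsubsection*{Algebras of smooth functions}
Let \(\LIP_b(\B)\) be the algebra of bounded Lipschitz functions, and put \(\LIP_b^1(\B)\coloneqq C^1(\B)\cap\LIP_b(\B)\). The algebra of \textbf{smooth cylindrical functions} is
\begin{equation}\label{eq:cyl}
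\Cyl(\B)\coloneqq\big\{\psi(\xi_1,\dots,\xi_k)\;\big|\;k\in\N,\ \xi_i\in\B^*,\ \psi\in C^\infty(\R^k)\cap\LIP_b(\R^k)\big\}.
\end{equation}
It is dense in \(L^p(\mu)\) for every finite \(\mu\). A unital subalgebra \(\mathscr A\) of \(\LIP_b(\B)\) is \textbf{compatible} \cite{Sav} if, for all \(x,y\in\B\), the supremum of \(|g(x)-g(y)|\) over the \(1\)-Lipschitz functions \(g\in\mathscr A\) equals \(\|x-y\|\).

A \textbf{modulus of continuity} is a non-decreasing function \(\vartheta\colon[0,\infty)\to[0,\infty)\) with \(\vartheta(r)\to0\) as \(r\to0\). For \(\X\subseteq\B\), the class \(C^\vartheta(\X)\) consists of the functions \(g\) such that \(|g(x)-g(y)|\leq C_g\vartheta(\|x-y\|)\) on \(\X\), for some constant \(C_g\).

\subsection{Sobolev calculus on weighted Banach spaces}
\subsubsection*{Metric Sobolev spaces}
We denote by \(W^{1,p}(\B,\mu)\) the Newtonian space modulo \(\mu\)-a.e.\ equality. It is a Banach space with norm \((\int|f|^p+|\D_\mu f|^p\,\d\mu)^{1/p}\), where \(|\D_\mu f|\) is the minimal \(p\)-weak upper gradient. It coincides with the space defined by relaxation and, for \(p>1\), with the space defined via test plans that is used in \cite{PR}; see \cite{AGS,EB,AILP1}. We need the following facts.
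\begin{itemize}
\item[(S1)] If \(\mu\) is concentrated on a closed set \(\X\), then \(W^{1,p}(\B,\mu)\) is the Newtonian space of \((\X,\mu)\). In particular, if \(\X\) is compact, \(f\in C(\X)\), and \(|f(\gamma_1)-f(\gamma_0)|\leq{\rm length}(\gamma)\) for all rectifiable curves in \(\X\), then \(f\in W^{1,p}(\B,\mu)\) and \(|\D_\mu f|\leq1\).
\item[(S2)] The slope of a Lipschitz function is an upper gradient, so \(|\D_\mu g|\leq|\d g|\) for \(g\in\LIP_b^1(\B)\). If \(p>1\), a weak \(L^p(\mu)\)-limit of a bounded sequence in \(W^{1,p}(\B,\mu)\) belongs to \(W^{1,p}(\B,\mu)\).
\item[(S3)] For every \(f\in W^{1,p}(\B,\mu)\) there are \(f_n\in\Cyl(\B)\) with \(f_n\to f\) and \(|\d f_n|\to|\D_\mu f|\) in \(L^p(\mu)\). This is \cite[Theorem 4.1]{Pa}; for \(p>1\) see also \cite{Sav,LP}.
\end{itemize}
By (S1) and the Banach--Mazur theorem, this setting includes all compact metric measure spaces.

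\subsubsection*{Test plans}
A \textbf{\((C,L)\)-plan} is a Borel probability measure \(\ppi\) on \(C([0,1];\B)\), concentrated on \(L\)-Lipschitz curves, such that the law of \(\gamma_t\) is at most \(C\mu\) for every \(t\in[0,1]\).

\begin{lemma}\label{lem:plan}
If \(\ppi\) is a \((C,L)\)-plan and \(f\in W^{1,p}(\B,\mu)\), then \(|f(\gamma_1)-f(\gamma_0)|\leq L\int_0^1|\D_\mu f|(\gamma_t)\,\d t\) for \(\ppi\)-a.e.\ \(\gamma\). In particular,
\begin{equation}\label{eq:plan}
\int|f(\gamma_1)-f(\gamma_0)|\,\d\ppi(\gamma)\leq CL\int|\D_\mu f|\,\d\mu.
\end{equation}
\end{lemma}
\begin{proof}
The functions in (S3) satisfy \(|f_n(\gamma_1)-f_n(\gamma_0)|\leq L\int_0^1|\d f_n|(\gamma_t)\,\d t\). By the bound on the laws of \(\gamma_t\), both sides converge in \(L^1(\ppi)\).
\end{proof}

\subsubsection*{Divergence and weak differentials}
A field \(v\in L^q(\mu;\B)\) belongs to \(D_q(\div_\mu)\) if there is \(\div_\mu v\in L^q(\mu)\) with
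\begin{equation}\label{eq:div}
\int\d g(v)\,\d\mu=-\int g\,\div_\mu v\,\d\mu\quad\text{for every }g\in\LIP_b^1(\B).
\end{equation}
For \(f\in L^p(\mu)\) and a subalgebra \(\mathscr A\) of \(\LIP_b^1(\B)\), the set of \textbf{weak differentials} of \(f\) is
\begin{equation}\label{eq:WD}
\WD_\mu^p(f;\mathscr A)\coloneqq\big\{\omega\in L^p(\mu;\B^*)\;\big|\;g_n\rightharpoonup f\text{ and }\d g_n\rightharpoonup\omega\text{ weakly, for some }(g_n)_n\subseteq\mathscr A\big\}.
\end{equation}

\begin{remark}\label{rmk:Mazur}{\rm
By Mazur's lemma, both convergences in \eqref{eq:WD} can be taken to be strong. Then \((g_n)_n\) is Cauchy in \(W^{1,p}(\B,\mu)\) by (S2). Therefore, if \(\omega\in\WD^p_\mu(f;\mathscr A)\), then \(f\) lies in the closure of \(\mathscr A\) in \(W^{1,p}(\B,\mu)\), and \(|\D_\mu f|\leq|\omega|\).
\fr}\end{remark}

We shall compare three conditions on a function \(f\in L^p(\mu)\):
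\begin{itemize}
\item[a)] \(f\in W^{1,p}(\B,\mu)\).
\item[b)] The functional \(v\mapsto\int f\,\div_\mu v\,\d\mu\) on \(D_q(\div_\mu)\) is bounded for the norm of \(L^q(\mu;\B)\).
\item[c)] \(\WD_\mu^p(f;\mathscr A)\neq\varnothing\).
\end{itemize}

\begin{theorem}[{\cite[Theorem 3.1]{PR}}]\label{thm:PR}
Let \((\B,\mu)\) be a weighted Banach space and \(p\in(1,\infty)\). If \(\B\) has the RNP, then {\rm a)} and {\rm b)} are equivalent. If \(\B\) is reflexive, they are also equivalent to {\rm c)}, for every compatible subalgebra \(\mathscr A\) of \(\LIP_b^1(\B)\).
\end{theorem}

\section{Main results}
We begin with the spaces on which a) and c) are equivalent.

\begin{theorem}[Weak differentials and strong density]\label{thm:main}
Let \(\B\) be a separable Banach space and \(p\in[1,\infty)\). The following are equivalent:
\begin{itemize}
\item[\rm i)] \(\B\) is an Asplund space with the RNP.
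\item[\rm ii)] Conditions {\rm a)} and {\rm c)} are equivalent for every finite \(\mu\) and every algebra \(\mathscr A\) such that \(\Cyl(\B)\subseteq\mathscr A\subseteq\LIP_b^1(\B)\).
\item[\rm iii)] \(\Cyl(\B)\) is strongly dense in \(W^{1,p}(\B,\mu)\) for every finite \(\mu\).
\item[\rm iv)] \(\LIP_b(\B)\) is strongly dense in \(W^{1,p}(\B,\mu)\) for every finite \(\mu\).
\end{itemize}
If they hold, then for \(\mu\) and \(\mathscr A\) as in {\rm ii)} and every \(f\in W^{1,p}(\B,\mu)\) we have, in the \(\mu\)-a.e.\ order,
\begin{equation}\label{eq:min}
|\D_\mu f|=\min\big\{|\omega|\;\big|\;\omega\in\WD_\mu^p(f;\mathscr A)\big\}.
\end{equation}
\end{theorem}

The implication from iv) to i) is the case \(\vartheta(r)=r\) of a stronger statement.

\begin{theorem}[Failure of strong density]\label{thm:fail}
Let \(\B\) be a separable Banach space that is not Asplund or fails the RNP, and let \(\vartheta\) be a modulus of continuity. Then there are a compact set \(\X\subseteq\B\), a probability measure \(\mu\) on \(\X\), a function \(f\in C(\X)\) and a constant \(c>0\) with the following property. For every \(p\in[1,\infty)\) we have \(f\in W^{1,p}(\B,\mu)\), \(|\D_\mu f|\leq1\), and
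\[
\int|\D_\mu(f-g)|\,\d\mu\geq c\quad\text{for every }g\in C^\vartheta(\X)\cap W^{1,p}(\B,\mu).
\]
\end{theorem}

For example, the choice \(\vartheta(r)=1/\log(2+1/r)\) excludes all H\"older functions at once. The next two results show that the hypotheses of Theorem \ref{thm:PR} are necessary.

\begin{theorem}[Divergence]\label{thm:div}
Let \(\B\) be a separable Banach space and \(p\in(1,\infty)\). Then {\rm a)} and {\rm b)} are equivalent for every finite \(\mu\) if and only if \(\B\) has the RNP. If the RNP fails, there is \(\mu\) such that \(D_q(\div_\mu)=\{0\}\) and \(W^{1,p}(\B,\mu)\neq L^p(\mu)\).
\end{theorem}

\begin{theorem}[Arbitrary compatible algebras]\label{thm:alg}
Let \(\B\) be a separable Banach space and \(p\in(1,\infty)\). Then \(\B\) is reflexive if and only if {\rm a)} and {\rm c)} are equivalent for every equivalent norm on \(\B\), every finite \(\mu\), and every subalgebra \(\mathscr A\) of \(\LIP_b^1(\B)\) that is compatible with that norm.
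\end{theorem}

Theorem \ref{thm:main} also has a consequence for separability.

\begin{corollary}\label{cor:sep}
If \((\B,\mu)\) is a weighted Banach space and \(\B\) is Asplund with the RNP, then \(W^{1,p}(\B,\mu)\) is separable for every \(p\in[1,\infty)\).
\end{corollary}
\begin{proof}
The pairs \((g,\d g)\) with \(g\in\Cyl(\B)\) lie in the separable space \(L^p(\mu)\times L^p(\mu;\B^*)\). By (S2) and iii), the map \((g,\d g)\mapsto g\) into \(W^{1,p}(\B,\mu)\) is continuous and has dense image.
\end{proof}

\begin{remark}{\rm
Some comments on the statements.\\
\textbf{i)} For reflexive \(\B\) and \(p>1\), the positive assertions of Theorem \ref{thm:main} are known \cite{ACM,Sav,PR}. Those proofs use weak compactness, which is unavailable here: for \(\B=J\), the space \(W^{1,p}(\B,\mu)\) need not be reflexive, by Lemma \ref{lem:cube}.\\
\textbf{ii)} In \cite[Theorem 3.2]{PR}, the equality \(|\D_\mu f|=|\omega|\) is stated for every weak differential. It should be read as \eqref{eq:min}, since all covectors are weak differentials when \(\mu\) is a Dirac mass.\\
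\textbf{iii)} Condition i) of Theorem \ref{thm:main} appears as a sufficient hypothesis for other purposes in \cite[Theorems 3.3 and 4.1]{PR} and \cite[Theorem 4.2]{CES}.\\
\textbf{iv)} Theorem \ref{thm:alg} is an isomorphic statement. We do not characterise the individual norms for which all compatible algebras work.
\fr}\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}
We argue by duality, as in \cite{BBS,LP}. The difficulty is that the dual of \(L^p(\mu;\B^*)\) consists of fields with values in \(\B^{**}\). The next lemma shows that having a divergence forces such a field to take values in \(\B\).

\begin{lemma}\label{lem:rep}
Let \((\B,\mu)\) be a weighted Banach space such that \(\B\) has the RNP, and let \(\Lambda\in L^p(\mu;\B^*)^*\). Assume that \(\Lambda(\d g_n)\to0\) for every equi-Lipschitz sequence \((g_n)_n\subseteq\Cyl(\B)\) converging to \(0\) in \(L^p(\mu)\). Then there is \(v\in L^q(\mu;\B)\) such that \(\Lambda(\omega)=\int\omega(v)\,\d\mu\) for every \(\omega\in L^p(\mu;\B^*)\).
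\end{lemma}
\begin{proof}
For \(\varphi\in L^p(\mu)\) define \(m(\varphi)\in\B^{**}\) by \(m(\varphi)(\xi)\coloneqq\Lambda(\varphi\xi)\), so that \(\|m(\varphi)\|\leq\|\Lambda\|\|\varphi\|_{L^p(\mu)}\). We claim that \(m(\varphi)\in\B\). By density we may assume that \(\varphi\in\Cyl(\B)\). Let \(\xi_n\to0\) weakly\(^*\) in \(\B^*\), and put \(g_n(x)\coloneqq\varphi(x)\sin\xi_n(x)\). These functions are cylindrical and equi-Lipschitz. By dominated convergence, \(g_n\to0\) in \(L^p(\mu)\), and
\[
\d_xg_n-\varphi(x)\xi_n=\varphi(x)\big(\cos\xi_n(x)-1\big)\xi_n+\big(\sin\xi_n(x)\big)\d_x\varphi
\]
converges to \(0\) in \(L^p(\mu;\B^*)\). Thus \(m(\varphi)(\xi_n)=\Lambda(\d g_n)+o(1)\to0\), and the claim follows from (B3).

Consequently, \(E\mapsto m(\mathbf 1_E)\) is a countably additive \(\B\)-valued measure that is absolutely continuous with respect to \(\mu\). Testing \(\Lambda\) on simple forms of pointwise norm at most \(1\), we see that its variation is at most \(\|\Lambda\|\mu(\B)^{1/p}\). By the RNP it has a density \(v\in L^1(\mu;\B)\), and \(\Lambda(\omega)=\int\omega(v)\,\d\mu\) for simple \(\omega\).

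Take a sequence \((\zeta_j)_j\) in the unit ball of \(\B^*\) with \(\zeta_1=0\) and \(\|\cdot\|=\sup_j\zeta_j\). For every simple \(\varphi\geq0\) and \(N\in\N\), there is a simple form \(\omega\) with \(|\omega|\leq\varphi\) and \(\omega(v)=\varphi\max_{j\leq N}\zeta_j(v)\). Letting \(N\to\infty\), we obtain \(\int\varphi|v|\,\d\mu\leq\|\Lambda\|\|\varphi\|_{L^p(\mu)}\). Hence \(v\in L^q(\mu;\B)\), and the representation extends to all \(\omega\) by density.
\end{proof}

This yields a complete description of the weak differentials, with no assumption on \(\B^*\).

\begin{proposition}\label{prop:WD}
Let \((\B,\mu)\) be a weighted Banach space such that \(\B\) has the RNP, and let \(\mathscr A\) be an algebra with \(\Cyl(\B)\subseteq\mathscr A\subseteq\LIP_b^1(\B)\). Let \(f\in L^p(\mu)\) and \(\omega\in L^p(\mu;\B^*)\). Then \(\omega\in\WD^p_\mu(f;\mathscr A)\) if and only if
\begin{equation}\label{eq:ibp}
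\int\omega(v)\,\d\mu=-\int f\,\div_\mu v\,\d\mu\quad\text{for every }v\in D_q(\div_\mu).
\end{equation}
\end{proposition}
\begin{proof}
Necessity follows by passing to the limit in \eqref{eq:div}. For sufficiency we may take \(\mathscr A=\Cyl(\B)\). By the Hahn--Banach theorem, it is enough to prove that \(\Lambda(\omega)=-\int fh\,\d\mu\) whenever \(h\in L^q(\mu)\) and \(\Lambda\in L^p(\mu;\B^*)^*\) satisfy
\[
\Lambda(\d g)=-\int gh\,\d\mu\quad\text{for every }g\in\Cyl(\B).
\]
Lemma \ref{lem:rep} represents such a \(\Lambda\) by a field \(v\in L^q(\mu;\B)\). In view of \eqref{eq:ibp}, it remains to show that \(v\in D_q(\div_\mu)\) and \(\div_\mu v=h\).

For \(u\in\LIP_b^1(\B)\) and \(\varphi\in\Cyl(\B)\), put
\[
R_u(\varphi)\coloneqq\int\varphi\,\d u(v)+u\big(\d\varphi(v)+\varphi h\big)\,\d\mu.
\]
This is linear in \(u\) and vanishes for \(u\in\Cyl(\B)\). Let \(u_n\) approximate \(u\) as in (S3). Since \(R_u=R_{u-u_n}\) and \(|\D_\mu u|\leq|\d u|\), in the limit we get \(|R_u(\varphi)|\leq2\int|\varphi||\d u||v|\,\d\mu\). So there is \(\rho\in L^1(\mu)\) with \(R_u(\varphi)=\int\varphi\rho\,\d\mu\) and \(|\rho|\leq2|\d u||v|\). It is unique, because cylindrical functions separate finite signed measures.

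Replacing \(u\) by \(u-w\) with \(w\in\Cyl(\B)\) does not change \(R_u\). Hence \(|\rho|\leq2|\d u-\d w||v|\) holds \(\mu\)-a.e.\ for each such \(w\). For every \(\varepsilon>0\), the open sets \(\{|\d u-\d w|<\varepsilon\}\) cover \(\B\), and by separability countably many of them suffice. Therefore \(\rho=0\). The identity \(R_u(1)=0\) is \eqref{eq:div} with \(\div_\mu v=h\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]\

\textbf{Step 1: proof of i)\(\Rightarrow\)ii) and of \eqref{eq:min}.}\\
Let \(f\in W^{1,p}(\B,\mu)\), and take \(f_n\) as in (S3). Passing to a subsequence, we have \(|\d f_n|\leq H\) for some \(H\in L^p(\mu)\) with \(H\geq1\). By (B1), the forms \(\d f_n/H\) are bounded in \(L^\infty(\mu;\B^*)\), which is the dual of the separable space \(L^1(\mu;\B)\). A further subsequence converges weakly\(^*\) to \(\omega/H\) for some \(\omega\in L^p(\mu;\B^*)\). Thus
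\[
\int\omega(v)\,\d\mu=\lim_n\int\d f_n(v)\,\d\mu\leq\int|\D_\mu f||v|\,\d\mu\quad\text{for every }v\in L^q(\mu;\B).
\]
This gives both \eqref{eq:ibp} and \(|\omega|\leq|\D_\mu f|\). By Proposition \ref{prop:WD}, \(\omega\in\WD^p_\mu(f;\mathscr A)\). Together with Remark \ref{rmk:Mazur}, this proves ii) and \eqref{eq:min}.

\smallskip
\textbf{Step 2: the remaining implications.}\\
Remark \ref{rmk:Mazur} with \(\mathscr A=\Cyl(\B)\) gives ii)\(\Rightarrow\)iii), and iii)\(\Rightarrow\)iv) is trivial. Finally, iv)\(\Rightarrow\)i) follows from Theorem \ref{thm:fail}, which we prove next.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fail} when \(\B\) is not Asplund}
We use an elementary form of Stegall's tree construction \cite{St}. Let \(Z\coloneqq\{-1,1\}^\N\). For a finite word \(s\) in \(\pm1\), possibly empty, we denote by \(|s|\) its length and by \(s^\pm\) its two one-letter extensions.

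\begin{lemma}\label{lem:tree}
Let \(Y\) be a separable Banach space with non-separable dual. Then there are \(\delta>0\), unit vectors \(v_s\in Y\) indexed by the finite words, and a weakly\(^*\) continuous map \(z\mapsto\xi_z\) from \(Z\) to the unit ball of \(Y^*\), such that
\[
(\xi_z-\xi_{z'})(v_s)\geq\delta\quad\text{whenever }z\text{ begins with }s^+\text{ and }z'\text{ begins with }s^-.
\]
\end{lemma}
\begin{proof}
For some \(\delta>0\), the unit ball of \(Y^*\) contains an uncountable set \(S\) whose points have mutual distances greater than \(\delta\). Give the ball its compact metrisable weak\(^*\) topology. After discarding countably many points, every open set that meets \(S\) contains uncountably many points of \(S\).

Starting from the whole ball, we define open sets \(O_s\) that meet \(S\). Given \(O_s\), pick distinct \(\xi^\pm\in S\cap O_s\) and a unit vector \(v_s\) with \((\xi^+-\xi^-)(v_s)>\delta\). Choose open neighbourhoods \(O_{s^\pm}\) of \(\xi^\pm\) on whose product this inequality persists, with closures in \(O_s\), and with diameters at most \(2^{-|s|}\) in a fixed metric for the topology. Let \(\xi_z\) be the unique point common to the sets \(O_s\) as \(s\) ranges over the initial words of \(z\).
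\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail} when \(\B\) is not Asplund]\

\textbf{Step 1: the measure and the function.}\\
Write \(\B=\R e\oplus Y\) with \(\|e\|=1\) and \(Y\) a closed hyperplane, and apply Lemma \ref{lem:tree} to \(Y\). Put \(r_n\coloneqq4^{-n}\), and choose \(\varepsilon_n>0\) such that \(\varepsilon_{n+1}\leq\varepsilon_n/3\) and \(\vartheta(2\varepsilon_n)\leq r_n/n\). Then \(b(z)\coloneqq\sum_{n\geq1}\varepsilon_nz_n\) is a homeomorphism from \(Z\) onto a Cantor subset of \(\R\). Since \(\sum_sr_{|s|+1}<\infty\), the sets
\[
K\coloneqq\Big\{\sum_sa_sv_s\;\Big|\;|a_s|\leq r_{|s|+1}\Big\},\qquad\X\coloneqq\{b(z)e+k\;|\;z\in Z,\ k\in K\}
\]
are compact. Let \(\mu\) be the law of \(b(z)e+\sum_sa_sv_s\), where all the variables \(z_n\) and \(a_s\) are independent and uniformly distributed. Define
\[
f(b(z)e+k)\coloneqq\xi_z(k).
\]
The map \((z,k)\mapsto b(z)e+k\) is a homeomorphism from \(Z\times K\) onto \(\X\), so \(f\) is well defined and continuous. Along every continuous curve in \(\X\) the parameter \(z\) is constant, and for fixed \(z\) the function \(f\) is \(1\)-Lipschitz. By (S1), \(f\in W^{1,p}(\B,\mu)\) and \(|\D_\mu f|\leq1\).

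\smallskip
\textbf{Step 2: the lower bound.}\\
Fix \(n\). Choose \(z\) uniformly and put \(s\coloneqq(z_1,\dots,z_{n-1})\). Then choose \(k\) as above, except that the single coefficient \(a_s\) is uniform on \([-r_n,0]\). We write \(\mathbb E_n\) for the corresponding expectation. The law of the segment \(t\mapsto b(z)e+k+tr_nv_s\) is a \((2,r_n)\)-plan. Hence, by \eqref{eq:plan}, the linear functional
\[
\Delta_n(g)\coloneqq\frac1{r_n}\mathbb E_n\big[z_nG_g(z,k)\big],\qquad G_g(z,k)\coloneqq g(b(z)e+k+r_nv_s)-g(b(z)e+k),
\]
satisfies \(|\Delta_n(g)|\leq2\int|\D_\mu g|\,\d\mu\) for every \(g\in W^{1,p}(\B,\mu)\).

Let \(z'\) be obtained from \(z\) by changing the sign of \(z_n\). This operation preserves \(s\) and the joint law of \((z,k)\), so
\[
\Delta_n(g)=\frac1{2r_n}\mathbb E_n\big[z_n\big(G_g(z,k)-G_g(z',k)\big)\big].
\]
Since \(G_f(z,k)=r_n\xi_z(v_s)\), Lemma \ref{lem:tree} gives \(\Delta_n(f)\geq\delta/2\). If \(g\in C^\vartheta(\X)\cap W^{1,p}(\B,\mu)\), then \(|b(z)-b(z')|=2\varepsilon_n\) gives \(|\Delta_n(g)|\leq C_g\vartheta(2\varepsilon_n)/r_n\leq C_g/n\). Applying \(\Delta_n\) to \(f-g\) and letting \(n\to\infty\), we conclude that \(\int|\D_\mu(f-g)|\,\d\mu\geq\delta/4\).
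\end{proof}

\subsection{Proof of Theorem \ref{thm:fail} when \(\B\) fails the RNP}
We shall build a Lipschitz curve that is transversal, at small scales, to an increasing sequence of finite-dimensional subspaces, and thicken it along those subspaces. The geometric input is a variant of a lemma of Huff and Morris \cite{HM}. We include the proof, which is the usual slicing argument.

\begin{lemma}\label{lem:HM}
If \(\B\) fails the RNP, there are \(\delta>0\) and a non-empty open subset \(U\) of the unit ball such that, for every finite-dimensional subspace \(F\) of \(\B\),
\[
U\subseteq\conv(U_F),\qquad\text{where }U_F\coloneqq\{y\in U\;|\;\dist(y,F)>\delta\}.
\]
\end{lemma}
\begin{proof}
By (B2), there are \(\delta\in(0,1/2)\) and a non-empty closed convex subset \(C\) of the ball of radius \(1/2\), all of whose slices have diameter greater than \(7\delta\). Fix \(F\), and put \(C_0\coloneqq\{y\in C:\dist(y,F)\geq2\delta\}\). We claim that \(\conv(C_0)\) is dense in \(C\).

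Bounded subsets of \(F\) are totally bounded. Therefore \(C\setminus C_0\) is covered by closed convex sets \(C_1,\dots,C_m\subseteq C\) of diameter at most \(6\delta\). Let \(D_j\) be the closed convex hull of \(C_0\cup\dots\cup C_j\), and let \(j\) be the first index with \(D_j=C\). Suppose that \(j\geq1\). Then \(D_{j-1}\neq\varnothing\), since \(C\neq C_j\). Choose \(\xi\in\B^*\) with \(\kappa\coloneqq\sup_C\xi-\sup_{D_{j-1}}\xi>0\).

The points \(x=(1-\lambda)y+\lambda y'\) with \(y\in C_j\), \(y'\in D_{j-1}\) and \(\lambda\in[0,1]\) are dense in \(C\). If such a point satisfies \(\xi(x)>\sup_C\xi-\eta\), then \(\|x-y\|\leq\lambda<\eta/\kappa\). The corresponding slice therefore has diameter at most \(6\delta+2\eta/\kappa\), which is impossible for small \(\eta\). Thus \(j=0\), as claimed.

Let \(U\coloneqq\{x+u:x\in C,\ \|u\|<\delta\}\). Given \(x+u\in U\), the claim allows us to write \(x+u=\sum_i\lambda_iy_i+u'\), where \(\sum_i\lambda_iy_i\) is a convex combination of points of \(C_0\) and \(\|u'\|<\delta\). Each \(y_i+u'\) belongs to \(U_F\).
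\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail} when \(\B\) fails the RNP]\

\textbf{Step 1: an inductive construction.}\\
Take \(U\) and \(\delta\) from Lemma \ref{lem:HM}. We construct continuous piecewise affine curves \(\Phi_n\colon[0,1]\to\B\) with velocities in \(U\), increasing finite-dimensional subspaces \(F_n\supseteq\Phi_n([0,1])\), and tolerances \(\eta_n>0\). Start with \(\Phi_0(t)\coloneqq tu_0\) for some non-zero \(u_0\in U\), with \(F_0\coloneqq\R u_0\) and \(\eta_0\coloneqq1\).

Suppose that \(\Phi_n\), \(F_n\) and \(\eta_n\) are given, and let \(Q_n\colon\B\to\B/F_n\) be the quotient map. First choose \(h_n\in(0,\min\{\eta_n,1/2\})\) and then \(\tau_n\in(0,\eta_n]\) such that
\begin{equation}\label{eq:h}
(1-h_n/\eta_n)^{\dim F_n}\geq1/2,\qquad\vartheta(4\tau_n)\leq2^{-n}h_n.
\end{equation}
Next choose a piecewise affine curve \(\Phi_{n+1}\) with velocities in \(U_{F_n}\) such that
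\[
\|\Phi_{n+1}-\Phi_n\|_\infty\leq\tau_n,\qquad Q_n\circ\Phi_{n+1}\text{ is injective}.
\]
To obtain it, write each velocity of \(\Phi_n\) as a convex combination \(\sum_i\lambda_iy_i\) of points of \(U_{F_n}\). Divide the corresponding interval into many short ones, and on each of them move with velocity \(y_i\) for a fraction \(\lambda_i\) of the time. This gives a curve within \(\tau_n/2\) of \(\Phi_n\). Now add \(tw\) to it, where \(w\) is a small vector outside the span of \(F_n\) and of the range of this curve. Such a \(w\) exists because \(\B\) is infinite-dimensional. The sum is injective modulo \(F_n\), and its finitely many velocities remain in the open set \(U_{F_n}\).

Let \(N_n\) be the \(\alpha_n\)-neighbourhood of the set of break points of \(\Phi_{n+1}\), with \(\alpha_n>0\) so small that \(\mathcal L^1(N_n)\leq2^{-n}\). Put \(\varphi_n(t)\coloneqq\mathcal L^1([0,t]\setminus N_n)\), so that \(|\varphi_n(t)-t|\leq2^{-n}\). If \(|t-t'|\leq\alpha_n\), then either \(\varphi_n(t)=\varphi_n(t')\), or \(\Phi_{n+1}\) is affine between \(t\) and \(t'\) with velocity in \(U_{F_n}\). In both cases
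\begin{equation}\label{eq:phi}
\delta|\varphi_n(t)-\varphi_n(t')|\leq\|Q_n\Phi_{n+1}(t)-Q_n\Phi_{n+1}(t')\|.
\end{equation}
By injectivity and compactness, there is \(r_n\in(0,1]\) such that \eqref{eq:phi} holds whenever its right-hand side is at most \(2r_n\). Finally, let \(F_{n+1}\) be the span of \(F_n\) and \(\Phi_{n+1}([0,1])\), and put
\[
\eta_{n+1}\coloneqq\min\{\tau_n/2,\;2^{-n}r_n/8\}.
\]

Since \(\eta_{n+1}\leq\eta_n/2\), we have \(\sum_{m>n}\eta_m\leq2\eta_{n+1}\). The curves \(\Phi_n\) converge uniformly to a \(1\)-Lipschitz curve \(\Phi\), and
\begin{equation}\label{eq:Phi}
\|\Phi-\Phi_{n+1}\|_\infty\leq2\eta_{n+1},\qquad\|\Phi-\Phi_n\|_\infty\leq2\tau_n.
\end{equation}

\smallskip
\textbf{Step 2: the measure and the function.}\\
Let \(K_m\) be the closed ball of radius \(\eta_m\) in \(F_m\), and define
\[
\Psi\colon[0,1]\times\prod_{m\geq0}K_m\to\B,\qquad\Psi(t,k)\coloneqq\Phi(t)+\sum_mk_m.
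\]
This map is continuous. Let \(\X\) be its compact image, and let \(\mu\) be the image under \(\Psi\) of the product of the normalised Lebesgue measures.

If \(x=\Psi(t,k)\), then \(Q_nk_m=0\) for \(m\leq n\). So \eqref{eq:Phi} gives \(\|Q_nx-Q_n\Phi_{n+1}(t)\|\leq4\eta_{n+1}\leq2^{-n}r_n/2\). If also \(x'=\Psi(t',k')\) and \(\|x-x'\|\leq r_n\), then \eqref{eq:phi} applies and yields
\begin{equation}\label{eq:key}
\delta|\varphi_n(t)-\varphi_n(t')|\leq\|x-x'\|+2^{-n}r_n.
\end{equation}
Taking \(x=x'\) and letting \(n\to\infty\), we see that \(x\) determines \(t\). Thus
\[
f(\Psi(t,k))\coloneqq\delta t
\]
defines a function on \(\X\). It is continuous, because \(f\circ\Psi\) is continuous and the domain of \(\Psi\) is compact.

Let \(\gamma\) be a curve of finite length \(\ell\) in \(\X\), whose endpoints have parameters \(t\) and \(t'\). Divide it into at most \(\ell/r_n+1\) arcs of length at most \(r_n\). Summing \eqref{eq:key} over the arcs gives
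\[
\delta|\varphi_n(t)-\varphi_n(t')|\leq\ell+2^{-n}(\ell+1).
\]
In the limit, \(|f(\gamma_1)-f(\gamma_0)|\leq\ell\). By (S1), \(f\in W^{1,p}(\B,\mu)\) and \(|\D_\mu f|\leq1\).

\smallskip
\textbf{Step 3: the lower bound.}\\
Fix \(n\). Choose independently \(t\) uniformly in \([0,1-h_n]\), \(k_n\) uniformly in the ball of radius \(\eta_n-h_n\) of \(F_n\), and the other \(k_m\) uniformly in \(K_m\). Consider the random curve
\[
\gamma_s\coloneqq\Phi(t+sh_n)-\big(\Phi_n(t+sh_n)-\Phi_n(t)\big)+\sum_mk_m,\qquad s\in[0,1].
\]
It is \(2h_n\)-Lipschitz. The point \(\gamma_s\) is the image under \(\Psi\) of the parameters obtained by the substitution
\[
(t,k_n)\mapsto\big(t+sh_n,\;k_n-\Phi_n(t+sh_n)+\Phi_n(t)\big).
\]
This substitution takes values in \([0,1]\times K_n\), and it preserves the Lebesgue measure of \(\R\times F_n\) by Fubini's theorem. By \eqref{eq:h} and \(h_n\leq1/2\), the law of \(\gamma\) is therefore a \((4,2h_n)\)-plan. Moreover, \(f(\gamma_1)-f(\gamma_0)=\delta h_n\).

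On the other hand, \(\|\gamma_1-\gamma_0\|\leq4\tau_n\) by \eqref{eq:Phi}. For \(g\in C^\vartheta(\X)\cap W^{1,p}(\B,\mu)\), \eqref{eq:h} then gives \(|g(\gamma_1)-g(\gamma_0)|\leq C_g2^{-n}h_n\). Applying \eqref{eq:plan} to \(f-g\), we obtain
\[
(\delta-C_g2^{-n})h_n\leq8h_n\int|\D_\mu(f-g)|\,\d\mu.
\]
Divide by \(h_n\) and let \(n\to\infty\). This proves the statement with \(c=\delta/8\).
\end{proof}

\subsection{Proof of Theorems \ref{thm:div} and \ref{thm:alg}}
In both theorems, sufficiency of the condition on \(\B\) is Theorem \ref{thm:PR}. We prove necessity.

\begin{proof}[Proof of Theorem \ref{thm:div}]
Suppose that \(\B\) fails the RNP. Choose \(e\in\B\) and \(\lambda\in\B^*\) with \(\lambda(e)=1\). The hyperplane \(\ker\lambda\) also fails the RNP, so by (B2) it contains a nowhere differentiable Lipschitz curve \(\sigma\). Put \(\Phi(t)\coloneqq\sigma(t)+te\), and let \(\mu\) be the image under \(\Phi\) of the Lebesgue measure on \([0,1]\).

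Let \(v\in D_q(\div_\mu)\), and put \(w\coloneqq v\circ\Phi\) and \(a\coloneqq\lambda(w)\). Testing \eqref{eq:div} with \(\psi\circ\lambda\), where \(\psi\in C_c^\infty(0,1)\), shows that \(a\in W^{1,q}(0,1)\) and \(a'=(\div_\mu v)\circ\Phi\). Next test with \((\psi\circ\lambda)\xi\), where \(\xi\in\B^*\) is truncated away from the support of \(\mu\). We get
\[
\int_0^1\psi\,\xi(w)\,\d t=-\int_0^1(\psi a)'\,\xi(\Phi)\,\d t=\int_0^1\psi a\,(\xi\circ\Phi)'\,\d t.
\]
Hence \(\xi(w)=a(\xi\circ\Phi)'\) almost everywhere. If the continuous function \(a\) were not identically zero, then on some interval \(\Phi\) would be a primitive of the Bochner integrable map \(w/a\). It would then be differentiable almost everywhere on that interval, a contradiction. So \(a=0\), and \(w=0\) by separability. Thus \(D_q(\div_\mu)=\{0\}\), and every \(f\in L^p(\mu)\) satisfies b).

If \(f\in W^{1,p}(\B,\mu)\), apply \eqref{eq:plan} to the curves \(s\mapsto\Phi(t+sh)\), with \(t\) uniform in \([0,1-h]\). This gives
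\[
\int_0^{1-h}|f(\Phi(t+h))-f(\Phi(t))|\,\d t\leq h\,{\rm Lip}(\Phi)\int|\D_\mu f|\,\d\mu,
\]
so \(f\circ\Phi\in BV(0,1)\). Consequently \(u\circ\lambda\notin W^{1,p}(\B,\mu)\) whenever \(u\in L^\infty(0,1)\setminus BV(0,1)\).
\end{proof}

\begin{lemma}\label{lem:cube}
On the unit ball of every separable Banach space \(\B\neq\{0\}\) there is a probability measure \(\mu\) such that
\begin{equation}\label{eq:cube}
\Big\|\int\d g\,\d\mu\Big\|_{\B^*}\leq\int|\D_\mu g|\,\d\mu\quad\text{for every }g\in\LIP_b^1(\B).
\end{equation}
In particular, \(\B^*\) embeds isomorphically into \(W^{1,p}(\B,\mu)\).
\end{lemma}
\begin{proof}
Let \((v_j)_{j\geq1}\) be dense in the unit sphere, and let \(\mu\) be the law of \(x=\sum_ja_jv_j\), with \(a_j\) independent and uniform in \([-2^{-j},2^{-j}]\). Conditioned on \(a_j\leq2^{-j}-h\), the segments from \(x\) to \(x+hv_j\) form a \(((1-2^{j-1}h)^{-1},h)\)-plan. Dividing \eqref{eq:plan} by \(h\) and letting \(h\to0\), we obtain \(|\int\d g(v_j)\,\d\mu|\leq\int|\D_\mu g|\,\d\mu\), whence \eqref{eq:cube}. Each \(\xi\in\B^*\) agrees near the unit ball with a cylindrical function, so \(\|\xi\|\leq\|\xi\|_{W^{1,p}(\B,\mu)}\leq2\|\xi\|\).
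\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Suppose that there is \(x^{**}\in\B^{**}\setminus\B\), and let \(N\coloneqq\ker x^{**}\subseteq\B^*\). Since \(\B\) is closed in \(\B^{**}\), the formula
\[
\|x\|'\coloneqq\sup\{\xi(x)\;|\;\xi\in N,\ \|\xi\|\leq1\}=\dist(x,\R x^{**})
\]
defines an equivalent norm on \(\B\), which we use from now on. Let \(\mathscr A\) be the algebra of the functions in \eqref{eq:cyl} with all \(\xi_i\in N\). It is compatible, by the definition of \(\|\cdot\|'\). Take \(\mu\) from Lemma \ref{lem:cube} and \(\xi\in\B^*\setminus N\). For \(g\in\mathscr A\) we have \(\int\d g\,\d\mu\in N\), so \eqref{eq:cube} gives
\[
\|\xi-g\|_{W^{1,p}(\B,\mu)}\geq\dist(\xi,N)>0.
\]
By Remark \ref{rmk:Mazur}, the Sobolev function \(\xi\) does not satisfy c).
\end{proof}

\section{Consequences for the metric vector calculus}
In this section \(p\in(1,\infty)\). The \textbf{cotangent module} of a metric measure space is an \(L^p(\mu)\)-normed \(L^\infty(\mu)\)-module \(\mathscr M\), equipped with a linear map \(\d_\mu\colon W^{1,p}\to\mathscr M\) such that \(|\d_\mu f|=|\D_\mu f|\) and the image of \(\d_\mu\) generates \(\mathscr M\). These properties determine it uniquely, and it is reflexive as a module if and only if it is reflexive as a Banach space; see \cite{Gi,AILP2}. If \(\mathscr M\) is reflexive, then so is \(W^{1,p}\), which embeds into \(L^p(\mu)\times\mathscr M\). The converse is false.

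\begin{theorem}[Reflexivity does not pass to the cotangent module]\label{thm:torus}
There is a compact abelian group \(\X\), with an invariant geodesic distance and Haar probability measure \(\mu\), such that for every \(p\in(1,\infty)\) the space \(W^{1,p}(\X,\mu)\) is reflexive and the cotangent module is the non-reflexive space \(L^p(\mu;J)\).
\end{theorem}
\begin{proof}\

\textbf{Step 1: the space.}\\
Let \(\X\coloneqq\prod_{n\geq1}\R/2^{-n}\mathbb Z\). For \(u\in J^*\), let \([u]\in\X\) be the class of the sequence \(u_n\coloneqq u(e_n)\), and define
\[
\sfd(x,y)\coloneqq\inf\{\|u\|_{J^*}\;|\;y=x+[u]\}.
\]
If \(\sfd_n\) is the distance of the \(n\)-th circle, then \(2^{-1/2}\sup_n\sfd_n(x_n,y_n)\leq\sfd(x,y)\leq\sum_n\sfd_n(x_n,y_n)\). Thus \(\sfd\) is an invariant distance inducing the product topology. The curves \(t\mapsto x+[tu]\) are \(\|u\|\)-Lipschitz, so \(\X\) is a compact length space, hence geodesic.

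Let \(\mathscr T\) be the algebra of trigonometric polynomials in finitely many coordinates. For \(f\in L^p(\mu)\), we understand \(\partial_nf\) in duality with \(\mathscr T\), and we put \(\nabla f\coloneqq(\partial_nf)_n\). Differentiating along the curves above shows that every \(g\in\mathscr T\) is Lipschitz, with slope at most \(\|\nabla g\|_J\). Hence \(|\D_\mu g|\leq\|\nabla g\|_J\).

\smallskip
\textbf{Step 2: if \(f\in W^{1,p}(\X,\mu)\), then \(\nabla f\in L^p(\mu;J)\) and \(\|\nabla f\|_J\leq|\D_\mu f|\).}\\
Let \(u\in J^*\) have finitely many non-zero coordinates. By Lemma \ref{lem:plan}, for each \(t>0\) we have
\[
\frac{|f(x+[tu])-f(x)|}{t}\leq\|u\|\int_0^1|\D_\mu f|(x+[stu])\,\d s\quad\text{for }\mu\text{-a.e.\ }x.
\]
As \(t\to0\), the right-hand side converges to \(\|u\||\D_\mu f|\) in \(L^p(\mu)\). Taking weak limits, we find that \(\partial_nf\in L^p(\mu)\) and \(|\sum_nu_n\partial_nf|\leq\|u\||\D_\mu f|\). Apply this to the countably many \(u\) with rational coordinates, and use that the basis is monotone. For \(\mu\)-a.e.\ \(x\) we obtain
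\[
\Big\|\sum_{n\leq N}\partial_nf(x)e_n\Big\|_J\leq|\D_\mu f|(x)\quad\text{for every }N.
\]
So the supremum in \eqref{eq:J} for the sequence \(\nabla f(x)\) is at most \(|\D_\mu f|(x)\). In particular, this sequence converges to a limit \(a(x)\). For \(\varphi\in\mathscr T\), dominated convergence gives
\[
\int\varphi a\,\d\mu=\lim_n\int\varphi\,\partial_nf\,\d\mu=-\lim_n\int f\,\partial_n\varphi\,\d\mu=0,
\]
because \(\varphi\) depends on finitely many coordinates. Hence \(a=0\) and \(\nabla f(x)\in J\) for \(\mu\)-a.e.\ \(x\). The map \(\nabla f\) is strongly measurable, being the pointwise limit of its partial sums.

\smallskip
\textbf{Step 3: identification of the cotangent module.}\\
Let \(\kappa_N\in\mathscr T\) be the product of the Fej\'er kernels of order \(N\) in the first \(N\) coordinates. These functions form an approximate identity on \(\X\). For \(f\in W^{1,p}(\X,\mu)\) we have \(f_N\coloneqq\kappa_N*f\in\mathscr T\) and \(\nabla f_N=\kappa_N*\nabla f\). Thus \(f_N\to f\) in \(L^p(\mu)\) and \(\nabla f_N\to\nabla f\) in \(L^p(\mu;J)\). By Step 1, \(f_N\to f\) in \(W^{1,p}(\X,\mu)\) and \(|\D_\mu f|\leq\|\nabla f\|_J\). With Step 2, equality holds.

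The gradient of \(\sin(2^{n+1}\pi x_n)\) is an almost everywhere non-zero multiple of \(e_n\), so gradients generate \(L^p(\mu;J)\). This space is therefore the cotangent module. It contains \(J\) as the subspace of constant maps, so it is not reflexive.

\smallskip
\textbf{Step 4: reflexivity of the Sobolev space.}\\
Let \((f_k)_k\) be bounded in \(W^{1,p}(\X,\mu)\). Along a subsequence, \(f_k\rightharpoonup f\) in \(L^p(\mu)\), and \(f\in W^{1,p}(\X,\mu)\) by (S2). By Step 2, \(\nabla f\in L^p(\mu;J)\). Integration by parts gives \(\int\varphi\,\partial_nf_k\,\d\mu\to\int\varphi\,\partial_nf\,\d\mu\) for all \(\varphi\in\mathscr T\) and all \(n\). The maps \(\varphi e_n^*\) span a dense subspace of \(L^q(\mu;J^*)\), which is the dual of \(L^p(\mu;J)\) by (B1). Hence \(\nabla f_k\rightharpoonup\nabla f\) weakly. Since \(f\mapsto(f,\nabla f)\) is an isomorphic embedding, \(f_k\rightharpoonup f\) weakly in \(W^{1,p}(\X,\mu)\). The Eberlein--\v Smulian theorem concludes the proof.
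\end{proof}

On the spaces of Theorem \ref{thm:main}, Gigli's question has a positive answer.

\begin{proposition}\label{prop:refl}
Let \((\B,\mu)\) be a weighted Banach space such that \(\B\) is Asplund and has the RNP. If \(W^{1,p}(\B,\mu)\) is reflexive, then so is the cotangent module.
\end{proposition}
\begin{proof}
Let \(T\) be the closure of \(D_q(\div_\mu)\) in \(L^q(\mu;\B)\). By \cite[Theorems 3.2 and 4.1]{PR}, the cotangent module is \(T^*\), and \(\d_\mu g=R(\d g)\) for \(g\in\LIP_b^1(\B)\). Here \(R\) is the surjective restriction map from \(L^p(\mu;\B^*)=L^q(\mu;\B)^*\) to \(T^*\).

Let \(V\in T^{**}\) and \(\Lambda\coloneqq V\circ R\). An equi-Lipschitz sequence \((g_n)_n\subseteq\Cyl(\B)\) converging to \(0\) in \(L^p(\mu)\) is bounded in \(W^{1,p}(\B,\mu)\), hence weakly null there by reflexivity. So \(\Lambda(\d g_n)=V(\d_\mu g_n)\to0\), and Lemma \ref{lem:rep} represents \(\Lambda\) by some \(v\in L^q(\mu;\B)\). As \(\Lambda\) vanishes on the annihilator of \(T\), we have \(v\in T\). Therefore \(T\) and \(T^*\) are reflexive.
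\end{proof}

Finally, reflexivity cannot be replaced by separability in the density criterion of \cite{ACM}.

\begin{remark}[Separability does not imply strong density]{\rm
The unit vectors \(s_n\coloneqq e_1+\dots+e_n\) form a monotone basis of \(J\); let \(P_k\) be its projections. Give \(\X\coloneqq\{\sum_nx_ns_n:x_n\in[0,2^{-n}]\}\) the product probability measure \(\mu\) and the distance
\[
\sfd(x,y)\coloneqq\sup_k\min\{\|P_k(x-y)\|_J,4^{-k}\}\leq\|x-y\|_J.
\]
It induces the norm topology on \(\X\). The \(\sfd\)-length of a curve \(\gamma\) is at least the norm length of each \(P_k\gamma\). By lower semicontinuity of length, it thus equals the norm length of \(\gamma\). So the Sobolev space of \((\X,\sfd,\mu)\) is \(W^{1,p}(J,\mu)\), which is separable by Corollary \ref{cor:sep}. It contains \(f(x)\coloneqq e_1^*(x)=\sum_nx_n\).

The segments from \(x\) to \(x+2^{-n-1}s_n\), conditioned on \(x_n\leq2^{-n-1}\), form a \((2,2^{-n-1})\)-plan. Along them \(f\) increases by \(2^{-n-1}\), while their endpoints are at \(\sfd\)-distance at most \(4^{-n}\). Letting \(n\to\infty\) in \eqref{eq:plan}, we get \(\int|\D_\mu(f-g)|\,\d\mu\geq1/2\) for every \(\sfd\)-Lipschitz function \(g\).
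\fr}\end{remark}

\end{document}
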